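\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\left\langle #1 \right\rangle}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title{Optimal binary embeddings, set by set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine, up to powers of $\log(1/\delta)$, how many bits are needed to encode a set $T\subset\R^n$ of diameter one so that Hamming distances reproduce Euclidean distances with additive error $\delta$. For maps that do not know the position of $T$, the answer is $\delta^{-2}\sup_{r\geq\delta}\ell_*^2((T-T)\cap rB_2^n)/r$, where $\ell_*$ is the gaussian width, and gaussian hyperplanes attain it. For arbitrary maps and convex $T$, it is $\delta^{-2}\sup_{r\gtrsim\delta}r\log\cN(T,r)$. For arbitrary maps into $\ell_1^m$ and arbitrary $T$, the optimal dimension is $\delta^{-2}\sup_{r\gtrsim\delta}r^2\log\cN(T,r)$. The lower bounds require only that the supremum exceed a multiple of $\log(1/\delta)$. They rest on an extension of Alon's theorem on perturbed identity matrices from the rank to the number of positive eigenvalues.
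\end{abstract}

\section{Introduction}

Our subject is the smallest discrete cube that contains an approximate copy of a given Euclidean set. Throughout, $T\subset\R^n$ has diameter $1$, which is only a normalization; $0<\delta\leq\delta_0$ for a small absolute constant $\delta_0$; and
$$
L=\log(1/\delta).
$$
The letters $c,C,c_0,c_1,\ldots$ stand for positive absolute constants, and $d_H$ is the Hamming distance.

\begin{Definition}\label{def:emb}
A map $f:T\to\{-1,1\}^m$ is a $\delta$-embedding of $T$, with scale $\kappa>0$, if
\begin{equation}\label{eq:emb}
\left|\frac{\kappa}{m}d_H(f(x),f(y))-\|x-y\|_2\right|\leq\delta
\end{equation}
for all $x,y\in T$.
\end{Definition}

The standard example is the \emph{gaussian tessellation}
\begin{equation}\label{eq:gauss}
f(t)=\sign(At+\tau),\qquad \kappa=\sqrt{2\pi}\lambda,
\end{equation}
where $A$ is an $m\times n$ standard gaussian matrix and $\tau$ is an independent uniform point of $[-\lambda,\lambda]^m$. Each bit records on which side of a random hyperplane $t$ lies. Such maps are used in similarity search and in one-bit compressed sensing, where $m$ is the cost of storing or of acquiring a point.

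The known estimates on $m$ involve two parameters. One is the covering number $\cN(T,r)$, the least number of open balls of radius $r$ with centres in $T$ that cover $T$. The other is the gaussian width $\ell_*(S)=\E\sup_{s\in S}|\inr{G,s}|$, where $G$ is a standard gaussian vector, together with its localization
$$
\omega(r)=\ell_*\bigl((T-T)\cap rB_2^n\bigr).
$$
Plan and Vershynin \cite{PlV14} proved that $C\ell_*^2(T)/\delta^6$ hyperplanes suffice for a subset of the sphere with its geodesic distance, and conjectured that the correct power of $1/\delta$ is $2$. Oymak and Recht \cite{OyR15} improved their estimate. For general sets, Dirksen, Mendelson and Stollenwerk obtained the following.

\begin{Theorem}\cite{DMS22}\label{thm:DMS}
There are absolute constants $c_0,\ldots,c_3$ with the following property. Assume that $0\in T$, and let $\theta=c_0\delta/\sqrt L$ and $\lambda=c_1\sqrt L$. If
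\begin{equation}\label{eq:DMS}
m\geq c_2\left(\lambda^2\frac{\log\cN(T,\theta)}{\delta^2}+\lambda\frac{\omega^2(\theta)}{\delta^3}\right),
\end{equation}
then \eqref{eq:gauss} is a $\delta$-embedding of $T$ with probability at least $1-2\exp(-c_3\delta^2m/\lambda^2)$.
\end{Theorem}

That paper also contains two lower bounds. The first term of \eqref{eq:DMS} is needed by \emph{every} random embedding, but on a \emph{specially constructed} set; see \cite{AlK17,YCP15} for other worst-case bounds. The second term is needed for convex bodies, but by the \emph{particular} map \eqref{eq:gauss}. The latter fact shows that gaussian hyperplanes do not achieve the conjectured rate, and Dirksen and Strachan \cite{DiS25} showed that the same happens on the sphere.

These results do not say how many bits a \emph{given} set requires, or whether some other map, perhaps unrelated to hyperplanes, does much better on it. We address both questions. We begin with maps that may depend on the shape of $T$ but, like \eqref{eq:gauss}, do not depend on its position.

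\begin{Definition}\label{def:obl}
A \emph{copy} of $T$ is a set $\Lambda T\subset 2B_2^n$, where $\Lambda t=z+Bt$ is an affine map of $\R^n$ with $\|B\|_{2\to2}\leq1$. A random map $f:\R^n\to\{-1,1\}^m$ is an \emph{oblivious $\delta$-embedding} of $T$ if there is a number $\kappa$ such that each fixed copy of $T$ is $\delta$-embedded by $f$, with scale $\kappa$, on an event of probability at least $0.99$.\footnote{Random maps are jointly measurable. Nothing else is assumed; in particular the bits need not be independent.}
\end{Definition}

The parameter that governs oblivious embeddings is
$$
\Gamma(T,\delta)=\sup_{r\geq\delta}\frac{\ell_*^2\bigl((T-T)\cap rB_2^n\bigr)}{r}.
$$

\begin{Theorem}\label{thm:upper}
There is an absolute constant $c_0$ such that if $\lambda=4\sqrt L$ and
$$
m\geq c_0L^3\,\frac{\Gamma(T,\delta)}{\delta^2},
$$
then the gaussian tessellation is an oblivious $\delta$-embedding of $T$.
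\end{Theorem}

The scale $r=1$ contributes the quantity conjectured in \cite{PlV14}, and the scale $r=\delta$ corresponds to the second term of \eqref{eq:DMS}. The proof adds a standard chaining argument (compare \cite{BiL15}) to that of Theorem~\ref{thm:DMS}. Our main result is the converse.

\begin{Theorem}\label{thm:obl}
There are absolute constants $c_0$ and $c_1$ such that, for every $T$ with $\Gamma(T,\delta)\geq c_0L$, every oblivious $\delta$-embedding of $T$ into $\{-1,1\}^m$ satisfies
$$
m\geq\frac{c_1}{L^{5/2}}\,\frac{\Gamma(T,\delta)}{\delta^2}.
$$
\end{Theorem}

\begin{tcolorbox}
On every set of at least logarithmic complexity, gaussian hyperplanes are optimal among all oblivious binary embeddings, up to a power of $\log(1/\delta)$. The loss depends neither on the set nor on the dimension.
\end{tcolorbox}

\begin{Remark}
Some assumption on $\Gamma$ is necessary. If $n=1$ then $\Gamma\leq1$, while $C/\delta$ equally spaced thresholds form an oblivious $\delta$-embedding. The assumption holds as soon as $\ell_*^2(T-T)\geq c_0\log(1/\delta)$.
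\end{Remark}

Next, let the map depend on $T$ in an arbitrary way. It may then round each point to a net, so the structure of $T$ below the scale $\delta$ no longer matters. For $\alpha\in\{1,2\}$ put
$$
E_\alpha(T,\delta)=\sup_{r\geq\delta}r^\alpha\log\cN(T,r).
$$

\begin{Theorem}\label{thm:convex}
There are absolute constants $c_0,\ldots,c_3$ with the following property. If $T$ is convex and $E_1(T,c_0\delta)\geq c_1L$, then the least $m$ for which $T$ has a $\delta$-embedding into $\{-1,1\}^m$ satisfies
$$
\frac{c_2}{L^{5/2}}\,\frac{E_1(T,c_0\delta)}{\delta^2}\leq m\leq c_3L^{5/2}\,\frac{E_1(T,\delta/8)}{\delta^2}.
$$
The upper bound is attained by rounding to a net and applying \eqref{eq:gauss}.
\end{Theorem}

For example, let $T=\frac12B_1^n$ and $L\leq c\sqrt n$. By the known entropy of $B_1^n$ \cite{Sch84}, the optimal number of bits is, up to powers of $L$, equal to $\delta^{-3}\log(en\delta^2)$ when $\delta\geq n^{-1/2}$ and to $\delta^{-2}\sqrt n$ otherwise. Theorem~\ref{thm:convex} is false without convexity, and the rounding cannot be omitted (see Section~\ref{sec:counter}). Thus we do not obtain a formula for data-dependent binary embeddings of non-convex sets, nor for the best arrangement of hyperplanes adapted to $T$.

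If the bits are replaced by real numbers, convexity is no longer needed.

\begin{Theorem}\label{thm:l1}
There are absolute constants $c_0,\ldots,c_3$ with the following property. Let $T$ be any set with $E_2(T,c_0\delta)\geq c_1L$. The least $m$ for which some map $F:T\to\R^m$ has $\bigl|\|F(x)-F(y)\|_1-\|x-y\|_2\bigr|\leq\delta$ for all $x,y\in T$ satisfies
$$
\frac{c_2}{L^{7/2}}\,\frac{E_2(T,c_0\delta)}{\delta^2}\leq m\leq c_3L^{2}\,\frac{E_2(T,\delta/8)}{\delta^2}.
$$
The upper bound is attained by rounding to a net and applying a gaussian matrix.
\end{Theorem}

By the inequalities of Sudakov and Dudley, $E_2(T,\delta)$ is essentially the squared gaussian width of a $\delta$-net of $T$. So the rate $\ell_*^2/\delta^2$ is the correct one before quantization, and for a convex set the price of quantization is the passage from $E_2$ to $E_1$. The proof also gives a bound on bi-Lipschitz embeddings.

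\begin{Corollary}\label{cor:l1}
Let $0<\eps\leq c_0$, and let $X$ be any set of at least $\eps^{-4}$ points of a Euclidean space whose distances lie in $[r,4r]$. If $X$ embeds into $\ell_1^m$ with distortion $1+\eps$, then
$$
m\geq c_1\frac{\log|X|}{\eps^2\log^{7/2}(1/\eps)}.
$$
In particular, if $n\geq6\log(1/\eps)$, every embedding of $\ell_2^n$ into $\ell_1^m$ with distortion $1+\eps$, linear or not, has $m\geq c_2n/(\eps^2\log^{7/2}(1/\eps))$.
\end{Corollary}

The last assertion matches Gordon's bound $Cn/\eps^2$ \cite{Gor85} up to the logarithm. A lower bound of this type, for linear embeddings of the worst $n$-dimensional subspace of $L_1$, was recently proved by Li \cite{Li26}.

The usual source of bounds of the form $\delta^{-2}\log N$ is Alon's theorem \cite{Alo09}: an $N\times N$ matrix that is entrywise $\eps$-close to the identity, where $\eps\geq N^{-1/2}$, has rank at least $c\log N/(\eps^2\log(1/\eps))$. It applies to nearly equilateral sets, but a general set has no such subset that is large enough. What is true of every separated set is that minus its distance matrix \emph{dominates} a multiple of a perturbed identity, as a quadratic form on the vectors of sum zero. Rank does not respect this order, but the number of positive eigenvalues does.

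\begin{Theorem}\label{thm:inertia}
Let $N^{-1/2}\leq\eps\leq1/10$, and let $M$ be a real symmetric $N\times N$ matrix with $M_{ii}\geq1$ and $|M_{ij}|\leq\eps$ for $i\neq j$. Then the number of positive eigenvalues of $M$ is at least
$$
\frac{\log N}{400\,\eps^2\log(1/\eps)}.
$$
\end{Theorem}

Alon's proof takes entrywise powers, under which the negative part of $M$ creates new positive eigenvalues. In Section~\ref{sec:generic} we construct a dual certificate instead. It yields Theorem~\ref{thm:inertia}, and it is stable enough to be used for embeddings. The upper bounds are proved in Section~\ref{sec:upper}. Section~\ref{sec:convex} adds the observation that only about $rm$ of the bits do substantial work in a ball of radius $r$, and this gives Theorem~\ref{thm:convex}. For Theorem~\ref{thm:obl} one must also detect the scales below $\delta$, which is done in Section~\ref{sec:obl} with Neeman's noise stability inequality \cite{Nee14}. Theorem~\ref{thm:l1} is completed in Section~\ref{sec:l1}. Standard facts on gaussian processes and concentration can be found in \cite{Ver18}.

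\section{A generic obstruction}\label{sec:generic}

The first step involves no geometry. Matrices are indexed by a finite set $X$, the symbol $\preceq$ denotes the semidefinite order, and $\circ$ is the entrywise product.

\begin{Theorem}\label{thm:generic}
Let $K\geq5$ and $N=|X|\geq K^2$. Let $V\subset\R^X$ be spanned by the constant function and $k$ other functions, where
\begin{equation}\label{eq:k}
k\leq\frac{K^2\log N}{100\log K}.
\end{equation}
Then there are a symmetric matrix $W$ and a diagonal matrix $D$ such that
\begin{description}
\item{$(a)$} $Wv=0$ for every $v\in V$;
\item{$(b)$} $0\preceq W\preceq D$, \ $\tr W=1$ and $\tr D\leq2$;
\item{$(c)$} $\sum_{x\neq y}|W_{xy}|\leq K$.
\end{description}
\end{Theorem}

The proof counts polynomials of low degree, as Alon's does. It then multiplies two projections of consecutive degrees, in the spirit of the Christoffel--Darboux kernels in \cite{MRRW77}. We first need a change of density, which is a form of the radial isotropic position of Barthe and Forster \cite{Bar98,For02}. A proof is given in Appendix~\ref{app:density}.

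\begin{Lemma}\label{lem:density}
Let $U\subset\R^X$ be a subspace that contains the constants, with $\dim U\leq|X|/3$. There is a nonzero function $\varphi:X\to[0,\infty)$ such that all the diagonal entries of the orthogonal projection onto $\varphi U=\{\varphi g:g\in U\}$ are at most $1/2$.
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $p=\lfloor\log N/(2\log K)\rfloor\geq1$. Then $p\geq\log N/(4\log K)$, and so $k\leq K^2p/25$. Let $V_0$ be the constants, and let $V_j$ be the span of the pointwise products of $j$ elements of $V$. These spaces increase with $j$, and
$$
\dim V_p\leq\binom{k+p}{p}\leq\left(e\Bigl(1+\frac{K^2}{25}\Bigr)\right)^p\leq\left(\frac{K^2}{4}\right)^p\leq\frac N4.
$$
Take $\varphi$ from Lemma~\ref{lem:density} with $U=V_p$. Let $P_j$ be the orthogonal projection onto $\varphi V_j$ and let $d_j$ be its rank. Since $d_0=1$ and $d_p\leq(K^2/4)^p$, there is some $1\leq j\leq p$ with $d_j\leq K^2d_{j-1}/4$. Define
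$$
W_0=(I-P_j)\circ P_{j-1}\qquad\text{and}\qquad D_0=I\circ P_{j-1}.
$$
By the Schur product theorem, $W_0\succeq0$ and $D_0-W_0=P_j\circ P_{j-1}\succeq0$. As $P_j\preceq P_p$, the diagonal entries of $P_j$ are at most $1/2$, and therefore
$$
\tr W_0\geq\tfrac12d_{j-1}=\tfrac12\tr D_0.
$$
If $v\in V$, multiplication by $v$ maps $\varphi V_{j-1}$ into $\varphi V_j$. Hence
$$
v^TW_0v=\tr\bigl(\diag(v)(I-P_j)\diag(v)P_{j-1}\bigr)=0,
$$
and $W_0v=0$ because $W_0\succeq0$. Finally, by the Cauchy--Schwarz inequality,
$$
\sum_{x\neq y}|(W_0)_{xy}|\leq\sum_{x,y}|(P_j)_{xy}|\,|(P_{j-1})_{xy}|\leq\sqrt{d_jd_{j-1}}\leq\frac K2d_{j-1}.
$$
It remains to divide $W_0$ and $D_0$ by $\tr W_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inertia}]
Let $K=1/(2\eps)$. If the assertion fails, the number $k$ of positive eigenvalues satisfies \eqref{eq:k}. Apply Theorem~\ref{thm:generic} to the span of the corresponding eigenvectors and the constants. The matrix $W$ is positive semidefinite and annihilates the positive part of $M$, so $\tr(WM)\leq0$. But $(b)$ and $(c)$ give $\tr(WM)\geq1-\eps K=1/2$.
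\end{proof}

\subsection{The Euclidean case}

For a scale $r$ we use the notation
\begin{equation}\label{eq:ueta}
u=\frac r\delta,\qquad\eta=\frac{r}{32\sqrt{\log u}}.
\end{equation}
From now on, $u_0$ is a sufficiently large absolute constant. Both the Hamming distance and the $\ell_1$ distance are squares of Hilbertian distances, so the next result applies to both.

\begin{Theorem}\label{thm:key}
Let $u\geq u_0$, and let $X\subset\R^n$ be a finite set of at least $u^2$ points at mutual distances at least $r$. Let $(v_x)_{x\in X}$ be vectors in a Hilbert space such that
\begin{equation}\label{eq:snow}
\bigl|\|v_x-v_y\|^2-\|x-y\|_2\bigr|\leq\delta\qquad\text{for all }x,y\in X.
\end{equation}
If all the $v_x$ are within distance $\sqrt\eta$ of an affine subspace of dimension $k$, then
$$
k\geq c\,\frac{u^2\log|X|}{\log^2u}.
$$
\end{Theorem}

\begin{proof}
Put $\sigma=r/\sqrt{\log u}$ and $K=\sigma/(16\delta)$, so that $\eta=\sigma/32$ and $5\leq K\leq u/2$. It suffices to show that \eqref{eq:k} fails; suppose that it holds. Write $v_x=\tilde v_x+e_x$, with $\tilde v_x$ in the affine subspace and $\|e_x\|^2\leq\eta$. Let $W$ and $D$ be given by Theorem~\ref{thm:generic} for the $k$ affine coordinates of $x\mapsto\tilde v_x$. Then $\sum_yW_{xy}=0$ and $\sum_yW_{xy}\tilde v_y=0$ for every $x$, whence
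$$
-\sum_{x,y}W_{xy}\|v_x-v_y\|^2=2\sum_{x,y}W_{xy}\inr{e_x,e_y}\leq2\sum_xD_{xx}\|e_x\|^2\leq4\eta.
$$
By \eqref{eq:snow} and $(c)$,
\begin{equation}\label{eq:Wupper}
-\sum_{x,y}W_{xy}\|x-y\|_2\leq4\eta+K\delta=\frac{3\sigma}{16}.
\end{equation}
In the other direction we use Schoenberg's representation \cite{Sch38}
$$
\|z\|_2=\frac1{\sqrt\pi}\int_0^\infty\bigl(1-e^{-\|z\|_2^2/s^2}\bigr)\,ds.
$$
Since the entries of $W$ sum to zero,
$$
-\sum_{x,y}W_{xy}\|x-y\|_2=\frac1{\sqrt\pi}\int_0^\infty\sum_{x,y}W_{xy}e^{-\|x-y\|_2^2/s^2}\,ds.
$$
The integrand is nonnegative, because $W$ and the gaussian kernel are positive semidefinite. For $s\leq\sigma$ it is at least $1-Ke^{-r^2/\sigma^2}=1-K/u\geq1/2$. The right-hand side is thus at least $\sigma/(2\sqrt\pi)>\sigma/4$, contradicting \eqref{eq:Wupper}.
\end{proof}

\subsection{Clusters}

Call $X$ an \emph{$r$-cluster} if $r\leq\|x-y\|_2\leq4r$ for all distinct $x,y\in X$. Theorem~\ref{thm:key} will be applied to a cluster that accounts for the entropy of $T$.

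\begin{Lemma}\label{lem:cluster}
Let $0<\theta\leq1$ and $\alpha\in\{1,2\}$. There are $r\in[\theta,1]$ and an $r$-cluster $X\subset T$ with $r^\alpha\log|X|\geq E_\alpha(T,\theta)/3$. If $E_\alpha(T,\theta)\geq12L$, then $|X|\geq(r/\delta)^4$.
\end{Lemma}

\begin{proof}
Let $h(r)$ be the logarithm of the largest cardinality of an $r$-cluster in $T$. A maximal $r$-separated subset of the intersection of $T$ with a ball of radius $2r$ is an $r$-cluster, so $\log\cN(T,r)\leq h(r)+\log\cN(T,2r)$. Both $h(r)$ and $\log\cN(T,r)$ vanish for $r>1$. Hence $\log\cN(T,r)\leq\sum_{j\geq0}h(2^jr)$, and $E_\alpha(T,\theta)\leq2\sup_{\theta\leq r\leq1}r^\alpha h(r)$. The last assertion follows from $r\leq1$.
\end{proof}

Given $0<\theta\leq1$, let $r_j=2^j\theta$ and let $J$ be the first index with $r_J>1$. Let $T_j\subset T$ be an $r_j$-net of cardinality $\cN(T,r_j)$, and let $\pi_j:T\to T_j$ be a nearest point map. Note that $T_J$ is a single point. Also put
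$$
\ell(\theta)=\sup_{x\in T}\ell_*\bigl((T-x)\cap\theta B_2^n\bigr).
$$
The following comparisons are routine and are verified in Appendix~\ref{app:compare}.

\begin{Lemma}\label{lem:compare}
If $0<\theta\leq\theta'\leq1$, then $\Gamma(T,\theta)\leq(\theta'/\theta)\Gamma(T,\theta')$ and
$$
cE_1(T,\theta)\leq\Gamma(T,\theta)\leq C\left(1+E_1(T,\theta)+\frac{\ell^2(\theta)}{\theta}\right).
$$
\end{Lemma}

\section{The upper bounds}\label{sec:upper}

In this section $f=(f_1,\ldots,f_m)$ is the map \eqref{eq:gauss} with $\lambda=4\sqrt L$. Since $T$ has diameter $1$, the numbers $\Gamma(T,\theta)$ and $E_\alpha(T,\theta)$ are bounded below by an absolute constant when $\theta\leq1/4$.

For real $a$ and $b$, the number $2\lambda\PP(\sign(a+\tau_1)\neq\sign(b+\tau_1))$ is the length of the part of the interval between $a$ and $b$ that lies in $[-\lambda,\lambda]$. Moreover, $\E(|\inr{G,x}|-\lambda)_+\leq2\sqrt{2/\pi}\,e^{-\lambda^2/8}$ when $\|x\|_2\leq2$. Consequently,
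\begin{equation}\label{eq:bias}
\|x-y\|_2-4\delta^2\leq\kappa\,\PP(f_1(x)\neq f_1(y))\leq\|x-y\|_2\qquad\text{for }x,y\in2B_2^n.
\end{equation}

\begin{Lemma}\label{lem:chain}
Let $\Lambda T$ be a copy of $T$, let $\delta/L\leq\theta\leq\delta$, and let $T_0$ be the $\theta$-net chosen above. If $m\geq CL^{5/2}E_1(T,\theta)/\delta^2$, then with probability at least $0.995$ the map $f$ is a $\delta/2$-embedding of $\Lambda T_0$.
\end{Lemma}

\begin{proof}
Write $E=E_1(T,\theta)$. Let $Z(x,y)$ be the difference between $\frac\kappa md_H(f(\Lambda x),f(\Lambda y))$ and its mean. For $x,y\in T_0$,
$$
Z(x,y)=\sum_{j<J}\bigl(Z(\pi_jx,\pi_jy)-Z(\pi_{j+1}x,\pi_{j+1}y)\bigr).
$$
The $j$-th term is $\kappa/m$ times a centred sum of $m$ independent variables with values in $\{-1,0,1\}$. The $i$-th variable vanishes unless $f_i$ separates $\Lambda\pi_jx$ from $\Lambda\pi_{j+1}x$, or $\Lambda\pi_jy$ from $\Lambda\pi_{j+1}y$. By \eqref{eq:bias} this has probability at most $6r_j/\kappa$. By Bernstein's inequality, with probability at least $1-2e^{-t}$ the $j$-th term has absolute value at most
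$$
C\left(\sqrt{\frac{\kappa r_jt}{m}}+\frac{\kappa t}{m}\right).
$$
There are at most $e^{4E/r_j}$ different terms at level $j$. Take $t=c_0E/r_j$ with $c_0$ large enough to make $\sum_{j<J}2e^{-(c_0-4)E/r_j}\leq0.005$. Since $J\leq CL$ and $\kappa\leq C\sqrt L$, with probability at least $0.995$,
$$
\max_{x,y\in T_0}|Z(x,y)|\leq C\left(J\sqrt{\frac{\kappa E}{m}}+\frac{\kappa E}{\theta m}\right)\leq\frac\delta4.
$$
Together with \eqref{eq:bias} this proves the lemma.
\end{proof}

The upper bound in Theorem~\ref{thm:convex} follows. Translate $T$ so that it contains $0$, take $\theta=\delta/8$, and use the map $f\circ\pi_0$.

For the upper bound in Theorem~\ref{thm:l1}, take the same $\theta$. Chaining along the nets $T_j$ gives
$$
\ell_*(T_0-T_0)\leq C\sum_{j<J}r_j\sqrt{1+\log|T_j|}\leq CL\sqrt{E_2(T,\theta)}.
$$
By \cite[Lemma 2.1]{PlV14}, every bounded set $S$ satisfies
$$
\E\sup_{z\in S}\left|\frac1m\|Az\|_1-\sqrt{\frac2\pi}\|z\|_2\right|\leq\frac{4\ell_*(S)}{\sqrt m}.
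$$
With $S=T_0-T_0$, we see that some realization of $F(x)=\sqrt{\pi/2}\,m^{-1}A\pi_0x$ has error at most $\delta$ once $m\geq CL^2E_2(T,\theta)/\delta^2$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Write $\Gamma=\Gamma(T,\delta)$, and fix a copy $\Lambda T$, where $\Lambda$ has linear part $B$. Let $\theta=c_1\delta/\sqrt L$, with $c_1$ a small constant that is chosen before $c_0$. By Lemma~\ref{lem:compare}, $E_1(T,\theta)\leq C\sqrt L\,\Gamma$, so Lemma~\ref{lem:chain} applies. We pass from the net to the whole set as in \cite{DMS22}.

Let $\beta=\delta/64$. For each $y$, the events $|(Ay+\tau)_i|\leq\beta$ are independent and have probability at most $\beta/\lambda$. Also, $\log|T_0|\leq CL\Gamma/\delta$ is at most a small multiple of $\beta m/\lambda$. By Chernoff's inequality, with probability at least $0.998$,
\begin{equation}\label{eq:margin}
\bigl|\{i:|(Ay+\tau)_i|\leq\beta\}\bigr|\leq2\beta m/\lambda\qquad\text{for every }y\in\Lambda T_0.
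\end{equation}
Let $k=\lceil\beta m/\lambda\rceil$, and let $\|v\|_{[k]}$ be the Euclidean norm of the $k$ coordinates of $v$ that are largest in absolute value. According to \cite[Theorem 2.5]{DMS22}, if $S\subset\theta B_2^n$, then with probability at least $1-2e^{-ck}$,
$$
\sup_{z\in S}\|Az\|_{[k]}\leq C\left(\ell_*(S)+\theta\sqrt{k\log(em/k)}\right).
$$
Take $S=B((T-T)\cap\theta B_2^n)$. Then $\ell_*(S)\leq\omega(\delta)\leq\sqrt{\delta\Gamma}$, while $\log(em/k)\leq2L$ and $k\geq c_0\Gamma/\delta$. So with probability at least $0.998$, $\|Az\|_{[k]}\leq\beta\sqrt k$ for all $z\in S$, and each such $Az$ has at most $k-1\leq\beta m/\lambda$ coordinates of absolute value greater than $\beta$. Since $\Lambda x-\Lambda\pi_0x\in S$, this and \eqref{eq:margin} give
$$
\frac\kappa md_H(f(\Lambda x),f(\Lambda\pi_0x))\leq3\sqrt{2\pi}\beta\leq\frac\delta8\qquad\text{for every }x\in T.
$$
With probability at least $0.99$, the error on $\Lambda T$ is therefore at most $\delta/2+\delta/4+2\theta\leq\delta$.
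\end{proof}

\section{Proof of Theorem \ref{thm:convex}}\label{sec:convex}

Let $f$ be a $\delta$-embedding, with scale $\kappa$, of a set $X$ as in Theorem~\ref{thm:key}. The vectors $v_x=\frac12\sqrt{\kappa/m}\,f(x)\in\R^m$ satisfy \eqref{eq:snow}, and so
\begin{equation}\label{eq:plain}
m\geq c\,\frac{r^2\log|X|}{\delta^2\log^2u}.
\end{equation}
This is too small by a factor of $r$. To recover that factor we add two points, placed far away on opposite sides of $X$. Almost all the work on $X$ has to be done by the bits that separate these two points. In the notation \eqref{eq:ueta}, let
\begin{equation}\label{eq:rho}
\rho=\frac{16r^2}{\eta}=512\,r\sqrt{\log u}.
\end{equation}

\begin{Lemma}\label{lem:segment}
Let $u\geq u_0$, and let $X\subset o+4rB_2^n$ be an $r$-cluster with $|X|\geq u^2$. Let $a=o+\rho e$ and $b=o-\rho e$ for a unit vector $e$. If $f$ is a $\delta$-embedding of $X\cup\{a,b\}$ into $\{-1,1\}^m$ with scale $\kappa$, then
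$$
m\geq c\,\kappa\,\frac{r\log|X|}{\delta^2\log^{5/2}u}.
$$
\end{Lemma}

\begin{proof}
Write $\tilde d=\frac\kappa md_H$ and let $I=\{i:f_i(a)\neq f_i(b)\}$. Then $|I|\leq3\rho m/\kappa$. For $x\in X$, the parallelogram law gives
$$
\|x-a\|_2+\|x-b\|_2\leq2\sqrt{\rho^2+\|x-o\|_2^2}\leq2\rho+\frac{16r^2}\rho=2\rho+\eta.
$$
Considering one coordinate at a time,
\begin{align*}
\frac\kappa m\bigl|\{i\notin I:f_i(x)\neq f_i(a)\}\bigr|
&=\frac12\Bigl(\tilde d(f(x),f(a))+\tilde d(f(x),f(b))-\tilde d(f(a),f(b))\Bigr)\\
&\leq\frac{\eta+3\delta}2\leq\eta.
\end{align*}
The left-hand side is the squared distance from $v_x$ to the affine subspace $v_a+\R^I$. By Theorem~\ref{thm:key}, $3\rho m/\kappa\geq cu^2\log|X|/\log^2u$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Only the lower bound remains. Take $c_0=2u_0$ and $c_1=12$. By Lemma~\ref{lem:cluster} there are $r\in[u_0\delta,1/2]$ and a $2r$-cluster $Y\subset T$ with $r\log|Y|\geq E_1(T,c_0\delta)/6$ and $|Y|\geq u^2$. Fix $y\in Y$, and $p,q\in T$ with $\|p-q\|_2\geq1/2$. The existence of this pair forces $\kappa\geq1/4$.

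By convexity, $T$ contains the $r$-cluster $X=\frac12Y+\frac14(p+q)$ and the segment $\frac12y+\frac12[p,q]$. The segment has length at least $1/4$, and its midpoint $o$ belongs to $X$. If $\rho\leq1/8$, it contains points $a$ and $b$ as in Lemma~\ref{lem:segment}. If $\rho>1/8$, then $r\geq c/\sqrt L$ and we use \eqref{eq:plain}. In either case $m\geq c\,r\log|X|/(\delta^2L^{5/2})$.
\end{proof}

\begin{Remark}
Let $r_*$ be a scale at which $r\log\cN(T,r)$ attains at least half of its supremum over $r>0$. Letting $\theta\to0$ in Lemma~\ref{lem:compare}, and using $\ell^2(\theta)\leq n\theta^2$, we find that $\Gamma(T,\delta)\leq CE_1(T,c_0\delta)$ whenever $c_0\delta\leq r_*$. For such $\delta$, and under the assumptions of Theorem~\ref{thm:convex}, the gaussian tessellation with no rounding is optimal among all maps into the cube, up to a power of $L$.
\end{Remark}

\subsection{Two counterexamples}\label{sec:counter}

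\emph{Convexity is needed.} Let $r=\sqrt\delta$. Let $T$ consist of $N$ points at mutual distance $r$ and one more point at distance $1$ from all of them. Then $E_1(T,c_0\delta)\geq\sqrt\delta\log N$, so for large $N$ the formula of Theorem~\ref{thm:convex} would give about $\delta^{-3/2}\log N$ bits. In fact $C\delta^{-1}\log N$ bits suffice. Take $m=\lceil C\delta^{-1}\log N\rceil$ and $N$ independent uniform subsets of $\{1,\ldots,m\}$ of size $k=\lfloor rm/2\rfloor$. The intersection of two of them has expected size at most $\delta m/4$. By Chernoff's inequality, with positive probability all the intersections have size at most $\delta m/3$. Assign these sets to the $N$ points, and assign $m-k$ further coordinates to the last point. This defines a $\delta$-embedding into $\{-1,1\}^{2m}$ with $\kappa=2$.

\smallskip
\noindent\emph{Rounding is needed.} Let $n\geq2$, let $\eps=\delta/100$, and let $T$ be $B_1^n+\eps B_2^n$ rescaled to diameter $1$. By Sudakov's inequality for $B_1^n$, $\log\cN(T,r)\leq Cr^{-2}\log n$ for $r\geq\delta/8$. Hence $CL^{5/2}\delta^{-3}\log n$ bits suffice. Now consider any $m\leq\eps^2n$ hyperplanes, and let $P$ be the orthogonal projection onto the span of their normals. Some basis vector satisfies $\|Pe_i\|_2\leq\eps$. After rescaling, $e_i-Pe_i$ is a point of $T$ of norm at least $1/3$, and none of the hyperplanes separates it from $0$.

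\section{Proof of Theorem \ref{thm:obl}}\label{sec:obl}

Let $f$ be an oblivious $\delta$-embedding of $T$ with $m$ bits, and put $\tilde d=\frac\kappa md_H$. If $x,y\in B_2^n$ and $\|x-y\|_2<1$, some similarity of ratio at most $1$ maps two points of $T$ to $x$ and $y$, and it maps $T$ into $2B_2^n$. Therefore
\begin{equation}\label{eq:pairs}
\text{each such pair satisfies \eqref{eq:emb} with probability at least }0.99.
\end{equation}
In particular, $\kappa\geq1/4$. In view of Lemma~\ref{lem:compare}, we have to bound the entropy and the local width of $T$ in terms of $m$.

\begin{Lemma}\label{lem:obl-entropy}
$E_1(T,u_0\delta)\leq12L+C\delta^2L^{5/2}m$.
\end{Lemma}

\begin{proof}
Assume that $E_1(T,u_0\delta)\geq12L$, and let $X$ be the $r$-cluster from Lemma~\ref{lem:cluster}, so that $|X|\geq u^4$. We must show that $m\geq c\,r\log|X|/(\delta^2L^{5/2})$. After a translation, $0\in X$, and then $T$ is a copy of itself. Let $\rho$ be as in \eqref{eq:rho}. If $\rho>1/8$, the claim follows from \eqref{eq:plain}.

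Otherwise, let $a=\rho e_1$ and $b=-\rho e_1$. By \eqref{eq:pairs}, the expected proportion of points $x\in X$ for which \eqref{eq:emb} fails at $(x,a)$ or at $(x,b)$ is at most $0.02$. With probability at least $0.96$ that proportion is at most $1/2$, and with probability at least $0.98$ the map $f$ is a $\delta$-embedding both of $X$ and of $\{a,b\}$. Thus some realization of $f$ is a $\delta$-embedding of $X'\cup\{a,b\}$, where $X'\subset X$ and $|X'|\geq|X|/2$. Now apply Lemma~\ref{lem:segment}.
\end{proof}

\subsection{The scales below $\delta$}

We use the following extension of Borell's noise stability theorem. Here $\gamma_n$ is the standard gaussian measure.

\begin{Theorem}\cite{Nee14}\label{thm:neeman}
Let $X_1,\ldots,X_k$ be jointly gaussian standard random vectors in $\R^n$ with $\E X_iX_j^T=\sigma_{ij}I_n$, where all $\sigma_{ij}\geq0$. Let $D_1,\ldots,D_k\subset\R^n$ be measurable, and let $H_i=\{x:x_1\leq t_i\}$ be half-spaces with $\gamma_n(H_i)=\gamma_n(D_i)$. Then
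$$
\PP(X_i\in D_i\text{ for all }i)\leq\PP(X_i\in H_i\text{ for all }i).
$$
\end{Theorem}

The idea is to place a small piece $S$ of $T$ at random near the origin. All of $S$ must receive nearly the same code, and only $\exp(C\delta Lm)$ codes are available there. By Theorem~\ref{thm:neeman}, any one code serves with probability at most $\exp(-c\ell_*^2(S)/\delta^2)$.

\begin{Lemma}\label{lem:obl-width}
If $\delta$ is smaller than a suitable absolute constant, then $\ell^2(\delta)\leq C\delta^2(1+\delta Lm)$.
\end{Lemma}

\begin{proof}
By translation it suffices to bound $\ell_*(S)$ when $0\in S\subset T\cap\delta B_2^n$ and $S$ is finite. Let $w(S)=\E\max_{s\in S}\inr{G,s}$, so that $\ell_*(S)\leq2w(S)$. As $w(S)\leq\delta\sqrt n$, we may assume that $n$ exceeds a large absolute constant.

Let $Y$ be a standard gaussian vector and $B$ an $n\times n$ standard gaussian matrix, with $Y$, $B$ and $f$ independent. Set
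$$
\Lambda t=\frac{15\delta Y+Bt}{3\sqrt n}.
$$
For $s\in S$ let $\mu_s$ be the law of $\Lambda s$, and for $z\in\{-1,1\}^m$ let
$$
D_z=\{y\in\R^n:\tilde d(f(y),z)\leq2\delta\}.
$$
We select a realization of $f$ by means of two observations.

First, let $y$ and $y'$ be independent with law $\mu_s$. With probability at least $0.99$, both lie in $\frac13B_2^n$ and $\|y-y'\|_2>5\delta$. By \eqref{eq:pairs}, the event $\tilde d(f(y),f(y'))\leq4\delta$ has probability at most $0.02$. This event occurs whenever $y$ and $y'$ lie in the same set $D_z$, so $\E_f\max_z\mu_s(D_z)^2\leq0.02$. Hence each $s\in S$ belongs to
$$
S_f=\{s\in S:\mu_s(D_z)\leq1/2\text{ for all }z\}
$$
with probability at least $0.92$. By considering the point at which $\max_{s\in S}\inr{G,s}\geq0$ is attained, we get $\E_fw(S_f\cup\{0\})\geq0.92\,w(S)$. Since $w(S_f\cup\{0\})\leq w(S)$, Markov's inequality shows that with probability at least $1-0.08-0.16$,
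\begin{equation}\label{eq:good1}
0\in S_f\qquad\text{and}\qquad w(S_f)\geq w(S)/2.
\end{equation}

Second, with probability at least $0.99$, both $\|B\|_{2\to2}$ and $\|Y\|_2$ are at most $3\sqrt n$. In that case $\Lambda T$ is a copy of $T$ and $\|\Lambda0\|_2\leq15\delta$. By Definition~\ref{def:obl} and \eqref{eq:pairs}, the event
$$
\mathcal A=\Bigl\{\tilde d(f(\Lambda0),f(0))\leq16\delta\ \text{ and }\ \tilde d(f(\Lambda s),f(\Lambda0))\leq2\delta\text{ for all }s\in S\Bigr\}
$$
has probability at least $0.97$. So $\PP_\Lambda(\mathcal A)\geq1/2$ with probability at least $0.94$ with respect to $f$.

Fix a realization of $f$ that satisfies \eqref{eq:good1} and $\PP_\Lambda(\mathcal A)\geq1/2$. Let $\mathcal Z$ be the set of all $z$ with $\tilde d(z,f(0))\leq16\delta$. Since $\kappa\geq1/4$, it is a Hamming ball of radius at most $64\delta m$, and $\log|\mathcal Z|\leq64\delta Lm$. Summing over the possible values of $f(\Lambda0)$,
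\begin{equation}\label{eq:sumz}
\frac12\leq\sum_{z\in\mathcal Z}\PP_\Lambda(\Lambda s\in D_z\text{ for all }s\in S_f).
\end{equation}
After normalization, the vectors $\Lambda s$ satisfy the assumptions of Theorem~\ref{thm:neeman}, because $(15\delta)^2+\inr{s,s'}\geq0$ for $s,s'\in S$. For $s\in S_f$ we have $\mu_s(D_z)\leq1/2$, so the corresponding half-space is contained in $\{x_1\leq0\}$. Each term in \eqref{eq:sumz} is therefore at most
$$
\PP\Bigl(15\delta Y_1+\max_{s\in S_f}(Bs)_1\leq0\Bigr)\leq\exp\left(-\frac{w^2(S_f)}{452\,\delta^2}\right).
$$
The last step is gaussian concentration for a function with mean $w(S_f)$ and Lipschitz constant at most $\sqrt{226}\,\delta$. We conclude that $w^2(S)/4\leq452\,\delta^2(\log2+64\delta Lm)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obl}]
Let $\theta=u_0\delta$. The map $f$ is also an oblivious $\theta$-embedding, so Lemma~\ref{lem:obl-width} applies with $\theta$ in place of $\delta$. Combining it with Lemmas~\ref{lem:compare} and \ref{lem:obl-entropy},
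$$
\Gamma(T,\delta)\leq u_0\Gamma(T,\theta)\leq C\left(1+E_1(T,\theta)+\frac{\ell^2(\theta)}\theta\right)\leq c_2L+c_2\delta^2L^{5/2}m.
$$
The theorem follows with $c_0=2c_2$.
\end{proof}

\section{Proof of Theorem \ref{thm:l1}}\label{sec:l1}

By Lemma~\ref{lem:cluster} with $\alpha=2$ and $\theta=u_0\delta$, the lower bound reduces to the following statement about clusters.

\begin{Lemma}\label{lem:l1}
Let $u\geq u_0$, and let $X$ be an $r$-cluster with $|X|\geq u^4$. If $F:X\to\R^m$ satisfies $\bigl|\|F(x)-F(y)\|_1-\|x-y\|_2\bigr|\leq\delta$ for all $x,y\in X$, then
$$
m\geq c\,\frac{u^2\log|X|}{\log^{7/2}u}.
$$
\end{Lemma}

\begin{proof}
We may assume that $m\leq u^2\log|X|/12$, and that $F$ vanishes at some point of $X$. Then $\|F(x)\|_1\leq5r$ on $X$. For $t\in\R$ let $\psi(t)\in L_2(\R)$ be the indicator of the interval between $0$ and $t$, and let $\Psi(z)=(\psi(z_i))_{i=1}^m$. Since $\|\Psi(z)-\Psi(z')\|^2=\|z-z'\|_1$, the vectors $v_x=\Psi(F(x))$ satisfy \eqref{eq:snow}. We show that many of them are close to a subspace whose dimension is not much larger than $m$.

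Let $\eps=\eta/(6r)=1/(192\sqrt{\log u})$, and consider the grid
$$
\mathcal G=\{0\}\cup\{\pm\eps(1+\eps)^j:j\geq0\}.
$$
Round each coordinate of $\frac mrF(x)$ towards $0$ to obtain $q(x)\in\mathcal G^m$. This changes a number $t$ by at most $\eps+\eps|t|$, so
\begin{equation}\label{eq:round}
\|q(x)\|_1\leq5m\qquad\text{and}\qquad\Bigl\|F(x)-\frac rmq(x)\Bigr\|_1\leq6\eps r=\eta.
\end{equation}
Let $q^+(x)$ be obtained from $q(x)$ by setting to zero the coordinates of absolute value at most $u^3$. Beyond $u^3$ the points of $\mathcal G$ are at least $1$ apart, and hence
$$
\sum_{t\in\mathcal G,\ |t|>u^3}e^{-|t|/u^2}\leq4u^2e^{-u}\leq u^{-2}.
$$
Every value $z$ of $q^+$ satisfies $1\leq e^{(5m-\|z\|_1)/u^2}$. Summing over $z$, the number of values of $q^+$ is at most
$$
e^{5m/u^2}(1+u^{-2})^m\leq e^{6m/u^2}\leq\sqrt{|X|}.
$$
Thus $q^+$ is constant on a set $X'\subset X$ with $|X'|\geq\sqrt{|X|}\geq u^2$. On $X'$, each coordinate of $q$ either is constant or lies in $\mathcal G\cap[-u^3,u^3]$, a set of at most $C\log^{3/2}u$ elements. The vectors $\Psi(\frac rmq(x))$, $x\in X'$, therefore span a space of dimension at most $Cm\log^{3/2}u$. By \eqref{eq:round}, each $v_x$ with $x\in X'$ is within $\sqrt\eta$ of that space. Theorem~\ref{thm:key}, applied to $X'$, completes the proof.
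\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:l1}]
After rescaling, an embedding of $X$ with distortion $1+\eps$ has additive error at most $4r\eps$. Apply Lemma~\ref{lem:l1}, which is invariant under scaling, with $u=1/(4\eps)$. For the last assertion, a maximal $1/2$-separated subset of $B_2^n$ is a $1/2$-cluster, and by comparison of volumes it has at least $2^n$ points.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:density}}\label{app:density}

For $Y\subset X$, let $d(Y)$ be the dimension of the space of restrictions of elements of $U$ to $Y$. It is positive when $Y\neq\emptyset$. Choose a nonempty $Y$ with $|Y|\geq3d(Y)$ that is minimal under inclusion, and put $d=d(Y)$. By minimality, $|Z|<3d(Z)$ for every nonempty proper subset $Z$ of $Y$. Removing one point shows that $|Y|=3d$.

A basis of the restricted space assigns to each $y\in Y$ a vector of values $a_y\in\R^d$. For $t\in\R^Y$ define
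$$
\Sigma(t)=\sum_{y\in Y}e^{t_y}a_ya_y^T,\qquad\Phi(t)=\log\det\Sigma(t)-\frac13\sum_{y\in Y}t_y.
$$
We claim that $\Phi$ is bounded below. Given $t$, enumerate $Y$ so that $t_1\geq\cdots\geq t_{3d}$, and select a basis $(a_y)_{y\in I}$ of $\R^d$ greedily in this order. The first $3i-2$ vectors span a space of dimension at least $i$, so the $i$-th selected vector is among them. Hence
$$
\sum_{y\in I}t_y\geq\sum_{i=1}^dt_{3i-2}\geq\frac13\sum_{y\in Y}t_y.
$$
By the Cauchy--Binet formula, $\Phi(t)\geq2\log|\det(a_y)_{y\in I}|$. There are finitely many bases, and the claim follows.

Consequently $\Phi(t)+\frac16\sqrt{1+\|t\|_2^2}$ attains its minimum, and at a minimizer $\|\nabla\Phi(t)\|_2\leq1/6$. Set $\varphi(y)=e^{t_y/2}$ on $Y$ and $\varphi=0$ elsewhere. The projection onto $\varphi U$ has diagonal entries $0$ outside $Y$, and at $y\in Y$ its diagonal entry is
$$
e^{t_y}a_y^T\Sigma(t)^{-1}a_y=\frac13+\partial_y\Phi(t)\leq\frac12.
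$$
\qed

\section{Proof of Lemma \ref{lem:compare}}\label{app:compare}

The first assertion holds because $\omega^2(r)/r\leq\omega^2(\theta')/\theta$ for $\theta\leq r\leq\theta'$.

Let $X$ be the $r$-cluster from Lemma~\ref{lem:cluster} with $\alpha=1$. A translate of $X$ lies in $(T-T)\cap4rB_2^n$. By Sudakov's inequality, $r^2\log|X|\leq C\omega^2(4r)\leq4Cr\,\Gamma(T,\theta)$, which gives the lower bound on $\Gamma$.

For the upper bound, gaussian concentration implies that for sets $S_1,\ldots,S_N\subset sB_2^n$,
\begin{equation}\label{eq:union}
\ell_*(S_1\cup\cdots\cup S_N)\leq\max_i\ell_*(S_i)+s\sqrt{2\log N}.
\end{equation}
Put $E=1+E_1(T,\theta)$, so that $1+\log|T_j|\leq E/r_j$ whenever $r_j\leq1$. Since $\omega$ is constant on $[1,\infty)$, it is enough to consider $\theta\leq r\leq1$. Choose $k$ with $r_k\leq r<2r_k$. For $x,y\in T$ with $\|x-y\|_2\leq r$, write
$$
x=(x-\pi_0x)+\sum_{j<k}(\pi_jx-\pi_{j+1}x)+\pi_kx,
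$$
and likewise for $y$. We have $\|\pi_jx-\pi_{j+1}x\|_2\leq3r_j$ and $\|\pi_kx-\pi_ky\|_2\leq4r_k$, while $x-\pi_0x$ lies in one of the sets $(T-t)\cap\theta B_2^n$ with $t\in T_0$. Applying \eqref{eq:union} to each term,
$$
\omega(r)\leq2\ell(\theta)+C\sum_{j\leq k}r_j\sqrt{E/r_j}\leq2\ell(\theta)+C\sqrt{Er}.
$$
Square and divide by $r\geq\theta$. \qed

\end{document}
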